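\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Bodies with congruent sections or projections]{On the classification of bodies with congruent sections or projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2010]{52A20, 52A15}
\keywords{convex body, congruent projections, congruent sections, unique determination}

\begin{abstract}
We construct two convex bodies in $\R^n$, $n\ge3$, whose projections onto every two-dimensional subspace are congruent, although the bodies are not even affinely equivalent. We then find all pairs of convex bodies with congruent $k$-dimensional projections, for $k=2$ and for $3\le k\le n-2$. In the second range the bodies are always congruent. We also show, with no assumption on symmetries, that directly congruent two-dimensional projections determine a convex body up to a translation and a reflection in the origin. In particular, the problem of Nakajima and S\"uss on projections is solved completely in $\R^3$.
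\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the following problem, which goes back to Nakajima \cite{Na} and S\"uss \cite{Su}. See \cite[Problems 3.2 and 7.3]{Ga} for it and for its analogue for sections.

\begin{prob}\label{p1}
Let $2\le k\le n-1$, and let $K,L\subset\R^n$ be convex bodies whose projections $K|H$ and $L|H$ are congruent for every $k$-dimensional subspace $H$. Must $L$ be a translate of $K$ or of $-K$?
\end{prob}

Here a congruence is an orthogonal map of $H$ followed by a translation. It is \emph{direct} if the orthogonal map is a rotation.

The answer is affirmative if all the congruences are translations \cite{Na,Su}, and for polytopes \cite{MR}. For directly congruent two-dimensional projections, Golubyatnikov \cite{Go} gave an affirmative answer provided that no projection has a rotational symmetry. Myroshnychenko \cite{M} extended this to $C^2$ functions under the same restriction, and Ryabogin \cite{R} removed the restriction when no translations are allowed. The restriction can fail on every plane even for bodies other than balls; see the recent paper \cite{MRS}. Partial results for $k=3,4$ are in \cite{ACR,ACR2}.

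Zhang \cite{Z} showed that the general answer is negative, for projections and for sections, by perturbing an ellipsoid near the ends of its longest and shortest axes. His two bodies are mirror images of each other. He asked, for sections, whether the bodies must always be related by a reflection in a subspace. The weakest form of this question is the following.

\begin{prob}\label{p2}
Under the assumptions of Problem \ref{p1}, or the corresponding assumptions on sections, must $K$ and $L$ be congruent?
\end{prob}

Our first result answers both questions in the negative for $k=2$. For $n=3$ it strengthens the main theorems of \cite{Z}.

\begin{thm}\label{tA}
For every $n\ge3$ there are $C^\infty_+$ convex bodies $K,L\subset\R^n$, not affinely equivalent, such that for every two-dimensional subspace $P$ some $\varphi\in O(P)$ maps $K|P$ onto $L|P$. The same is true with $K\cap P$ and $L\cap P$ in place of the projections.
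\end{thm}

The second result removes Golubyatnikov's restriction.

\begin{thm}\label{tB}
Let $K,L\subset\R^n$, $n\ge3$, be convex bodies whose projections onto every two-dimensional subspace are directly congruent. Then $L$ is a translate of $K$ or of $-K$.
\end{thm}

To describe all counterexamples to Problem \ref{p1}, let $Q(x)=\sum\lambda_ix_i^2$ in some orthonormal basis $e_1,\dots,e_n$, where
$\lambda_1>\lambda_2\ge\dots\ge\lambda_{n-1}>\lambda_n$.
Two functions $f,g$ on $S^{n-1}$ form a \emph{$Q$-pair} if
\[
f=e+u+w,\quad g=e+u-w,\quad u=\sgn(x_1)F_+(Q),\quad w=\sgn(x_n)F_-(Q).
\]
Here $e$ is even, and $F_\pm$ are continuous functions on $[\lambda_n,\lambda_1]$, not identically zero, with $F_+=0$ on $[\lambda_n,\lambda_2]$ and $F_-=0$ on $[\lambda_{n-1},\lambda_1]$. We impose one of two conditions on the even part.
\begin{itemize}
\item[(E$_2$)] On each two-dimensional subspace on which neither $u$ nor $w$ vanishes identically, $e$ is invariant under the reflections in the principal axes of the restriction of $Q$.
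\item[(E$_k$)] For $k\ge3$: the function $e$ is a function of $Q$ on $S^{n-1}$.
\end{itemize}

\begin{thm}\label{tC}
Let $k=2$ and $n\ge3$, or let $3\le k\le n-2$. Let $K,L\subset\R^n$ be convex bodies, where $L$ is not a translate of $\pm K$. Their projections onto all $k$-dimensional subspaces are congruent if and only if, after translations of $K$ and $L$, the support functions $h_K,h_L$ form a $Q$-pair satisfying {\rm(E$_k$)} for some $Q$.
\end{thm}

\begin{thm}\label{tD}
Let $k,n$ be as in Theorem \ref{tC}. Let $K$ and $L\ne\pm K$ be star bodies with positive Lipschitz radial functions, for instance convex bodies with the origin in their interiors. Then $L\cap H$ is an orthogonal image of $K\cap H$ for all $k$-dimensional subspaces $H$ if and only if $\rho_K,\rho_L$ form a $Q$-pair satisfying {\rm(E$_k$)} for some $Q$.
\end{thm}

For $k\ge3$, condition (E$_k$) gives $g(x)=f(x_1,\dots,x_{n-1},-x_n)$. So for $3\le k\le n-2$ the bodies in these theorems are mirror images, and the answer to Problem \ref{p2} for projections is affirmative. The case $k=n-1\ge3$ is not settled here, except under an extra hypothesis (Proposition \ref{hyper}). Nor do we treat sections with translations.

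The idea of building examples from level sets of a quadratic form is Zhang's, and his bodies give $Q$-pairs. Theorem \ref{tC} says that this mechanism is the only one. To prove it we differentiate a Lipschitz family of congruences, as is done for Banach's problem in \cite{IMN}. We then expand in Fourier series on a circle bundle, in the manner of \cite{GK}.

Section \ref{s2} contains notation and auxiliary results. Theorems \ref{tA} and \ref{tB} are proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} proves Theorem \ref{tC} for $k=2$, and Section \ref{s6} completes the proofs.

\section{Notation and auxiliary lemmata}\label{s2}

We write $G(n,k)$ for the Grassmannian and call the elements of $G(n,2)$ \emph{planes}. Functions on $S^{n-1}$ are extended to $\R^n$ by positive homogeneity of degree one. A quadratic form is identified with its symmetric operator, and $Q_H$ is its restriction to a subspace $H$. A form is \emph{scalar} if it is a multiple of $|x|^2$. The forms $Q$ and $\alpha Q+\beta|x|^2$, $\alpha\ne0$, are \emph{equivalent}. Values and level sets of $Q$ are taken on the unit sphere.

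We write $f\equiv g$ on $H$ if $f-g$ is linear on $H$. The functions $f,g$ are \emph{congruent on $H$} if $g\equiv f\circ\varphi$ on $H$ for some $\varphi\in O(H)$, and \emph{strictly congruent} if $g=f\circ\varphi$. Thus $K|H$ and $L|H$ are congruent exactly when $h_K$ and $h_L$ are congruent on $H$.

From now on $f$ and $g$ are Lipschitz. If they are congruent on all $H\in G(n,k)$, then their means over each $S^{n-1}\cap H$ agree. By Funk's theorem \cite[Appendix C]{Ga} they have the same even part $e$. We then write
\[
f=e+o,\qquad g=e+o',\qquad o=u+w,\qquad o'=u-w .
\]
Note that $g\equiv f$ means that $w$ is linear, and $g\equiv f(-\,\cdot)$ means that $u$ is linear. Let $\HH$ be the open set of planes on which neither $u$ nor $w$ is linear.

The first lemma is a version of a classical theorem of Kronecker.

\begin{lem}\label{kron}
Let $O\subset G(n,2)$ be open and $P\in O$. Suppose that a function $\Psi$ is a homogeneous polynomial of degree $d$ on each plane from $O$. Then $\Psi$ coincides with such a polynomial near $P\setminus\{0\}$. If $n=3$ and $\Psi$ is measurable, this also holds in the almost everywhere sense, and for homogeneous rational functions of bounded degree.
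\end{lem}

\begin{proof}
Since $P\setminus\{0\}$ is connected, we may work near one of its points, in an affine chart, where planes become lines. Choose coordinates in a small box so that all (or almost all) lines parallel to the axes satisfy the hypothesis. Interpolation in each variable shows that $\Psi$ is a polynomial. Its degree is at most $d$, because this is so on an open set of lines.

In the rational case let $d$ bound the degrees, and pick generic $s_0,\dots,s_{2d}$. Consider the equations $A(s_i,t)\Psi(s_i,t)=C(s_i,t)$ for polynomials $A,C$ of degree at most $d$ in $s$. These are $2d+1$ linear equations in $2d+2$ unknowns, with coefficients rational in $t$. They have a nonzero solution that is polynomial in $t$. Counting zeros in $s$ gives $\Psi(\cdot,t)=C/A$ for almost every $t$.
\end{proof}

The second assertion of the next lemma is known; see \cite[Theorem 1.3]{M}.

\begin{lem}\label{mix}
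If $u$ is not linear, the planes on which it is not linear cover the complement of a subspace of codimension at least two. If neither $u$ nor $w$ is linear, then $\HH\ne\emptyset$.
\end{lem}

\begin{proof}
The function $u$ is linear on all planes through $x$ if and only if $u(y+sx)=u(y)+su(x)$ for all $y$ and $s$. Such $x$ form a subspace $N$. If its codimension is at most one, then $u$ is linear. If $\HH=\emptyset$, then by Lemma \ref{kron} the function $w$ is locally linear on the connected dense set $\R^n\setminus N$. Hence $w$ is linear.
\end{proof}

\begin{lem}\label{select}
Let $\Gamma$ be $O(k)$ or $SO(k)$. Suppose that $f,g$ are congruent, by an element of $\Gamma$, on every $H$ in a nonempty open set $O\subset G(n,k)$. Then on some nonempty open subset of $O$ these elements $\varphi_H$, and the linear terms, can be chosen to be Lipschitz in $H$.
\end{lem}

\begin{proof}
Using a smooth local frame, regard the restrictions $f_H,g_H$ as elements of $L^2(S^{k-1})$ modulo linear functions. Choose $H_0\in O$ for which the stabilizer $\Gamma_0$ of $f_{H_0}$ has the least dimension and, subject to this, the fewest components. Let $\pi$ be the projection onto spherical harmonics of degree at most $N$. Descending chains of compact Lie groups terminate, so $\pi f_{H_0}$ has stabilizer $\Gamma_0$ for large $N$.

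By the slice theorem \cite{Br}, for $H$ near $H_0$ the stabilizer of $\pi f_H$ is conjugate to a subgroup of $\Gamma_0$. It contains the stabilizer of $f_H$. By minimality the two are equal and conjugate to $\Gamma_0$.

The points with this orbit type form a manifold that fibres smoothly over its orbit space \cite{Br}. So $(p,\varphi)\mapsto(p,\varphi p)$ is a submersion onto the manifold of pairs of such points in a common orbit. A smooth local section gives a Lipschitz $\varphi_H$ carrying $\pi f_H$ to $\pi g_H$. As the stabilizers agree, it carries $f_H$ to $g_H$. The linear term is $g-f\circ\varphi_H$.
\end{proof}

\begin{lem}\label{radon}
If $2\le k\le n-2$ and $f,g$ are congruent on all $H\in G(n,k)$, then they are congruent on all planes.
\end{lem}

\begin{proof}
We use the following theorem \cite{Gr,GR}: if $2\le k\le n-2$, a continuous function on $G(n,2)$ whose mean over $\{P:P\subset H\}$ is zero for every $H\in G(n,k)$ vanishes. Let $\Psi$ be the distance to a fixed $O(2)$-orbit in $L^2(S^1)$ modulo linear functions. The theorem applies to $P\mapsto\Psi(f|_P)-\Psi(g|_P)$, and such functions $\Psi$ separate orbits.
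\end{proof}

\begin{lem}\label{pair}
Let $f,g$ be a $Q$-pair.

{\rm(i)} Suppose that neither $u$ nor $w$ vanishes identically on $H\in G(n,k)$, $k\ge2$. Let $\mu_1\ge\dots\ge\mu_k$ be the eigenvalues of $Q_H$, with orthonormal eigenvectors $\eta_j$. Then $\mu_1$ and $\mu_k$ are simple, and on $H$
\[
u=\pm\sgn\la x,\eta_1\ra F_+(Q),\qquad w=\pm\sgn\la x,\eta_k\ra F_-(Q).
\]

{\rm(ii)} If {\rm(E$_k$)} holds, then $f,g$ are strictly congruent on all $H\in G(n,k)$.

{\rm(iii)} If $\ell,\ell'$ are linear and $(u+\ell)(w+\ell')=0$, then $\ell=\ell'=0$.
\end{lem}

\begin{proof}
(i) By the assumption and interlacing, $\mu_1>\lambda_2\ge\mu_2$. So the set $\{Q>\lambda_2\}$ in $H$ has two components, distinguished by the sign of $\la x,\eta_1\ra$. The coordinate $x_1$ does not vanish on them. The same argument applies to $w$.

(ii) If $w=0$ on $H$, use the identity. If $u=0$ on $H$, use $-I$. Otherwise use the reflection in $\eta_k^\perp$, as in \cite{Z}. It preserves $e$ and $u$ and changes the sign of $w$.

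(iii) If $\ell'\ne0$, then $u=-\ell$ on $\{Q>\lambda_2\}$. By symmetry $\ell$ is a multiple of $x_1$. But $x_1$ is not locally a function of $Q$, since $\lambda_2>\lambda_n$. So $u=0$, a contradiction. Likewise $\ell=0$.
\end{proof}

Part (ii) proves the ``if'' parts of Theorems \ref{tC} and \ref{tD}.

\section{Proof of Theorem \ref{tA}}\label{s3}

The point is that (E$_2$) leaves $e$ free on a part of the sphere. Let $Q=x_1^2-x_n^2$. Take a smooth nonzero function $\chi$ on $[-1,1]$ that vanishes on $[-1,1-\delta]$, and put
\[
u=\sgn(x_1)\chi(Q),\qquad w=\sgn(x_n)\chi(-Q).
\]
A plane on which neither function vanishes identically contains a unit vector close to $e_1$ and one close to $e_n$. For small $\delta$ it therefore misses a fixed small neighbourhood $U$ of $\pm e_2$ in $S^{n-1}$.

Choose linearly independent unit vectors $p_1,\dots,p_n\in U$ near $e_2$. Let $b_0$ be a sum of smooth even bumps with disjoint supports in $U$, where the $i$th bump has height $i$ and has its only peaks at $\pm p_i$. An orthogonal map preserving $b_0$ sends each $p_i$ to $\pm p_i$. Since $\la p_i,p_j\ra>0$, this map is $\pm I$.

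For small $\varepsilon>0$ the functions
\[
h_K=1+\varepsilon(b_0+u+w),\qquad h_L=1+\varepsilon(b_0+u-w)
\]
are support functions of $C^\infty_+$ bodies. They form a $Q$-pair satisfying (E$_2$), so they are strictly congruent on every plane. So are their reciprocals, which are the radial functions of the polar bodies $K^\circ$ and $L^\circ$.

The boundaries of all four bodies contain a fixed open set $\Omega\subset S^{n-1}$, which we may assume to fill more than half of the sphere. Suppose that affine maps $A_\varepsilon$ carry $K$ to $L$, or $K^\circ$ to $L^\circ$, along a sequence $\varepsilon\to0$. The bodies tend to the unit ball, so a subsequence converges to an orthogonal map $A_0$.

Since $A_0\Omega$ meets $\Omega$, for small $\varepsilon$ the map $A_\varepsilon$ sends an open piece of the sphere into the sphere. Hence it is orthogonal, and $h_L\circ A_\varepsilon=h_K$. The even parts give $A_\varepsilon=\pm I$. Then $w=0$ or $u=0$, which is false. \qed

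\section{Proof of Theorem \ref{tB}}\label{s4}

Let $n=3$. We identify a plane $P=\xi^\perp$ with its unit normal $\xi$, which ranges over a small spherical disc $O$. We shrink $O$ whenever it is convenient. Consider the frames $(x,t,\xi)$, where $x\in S^2\cap\xi^\perp$ and $t=\xi\times x$. Let $\theta$ be the angle of $x$, measured from a smooth unit vector field on $O$.

Let $Z$ be the vector field that rotates the frame about $x$:
\[
Zx=0,\qquad Zt=\xi,\qquad Z\xi=-t .
\]
For a Lipschitz function $v$ on $S^2$ put $v_t=\la\nabla v(x),t\ra=\partial_\theta v$ and $v_\xi=\la\nabla v(x),\xi\ra$. In the sense of distributions,
\[
Zv=0,\qquad Zv_t=v_\xi,\qquad Zv_\xi=-v_t .
\]
For a function $\alpha$ of $\xi$ we write $\alpha_x=d\alpha(x)$ and $\alpha_t=d\alpha(t)$. Thus $Z\alpha=-\alpha_t$.

An expression has \emph{order $d$} if it is a real sum $\sum a_j(\xi)e^{ij\theta}$ over $j=-d,-d+2,\dots,d$. Equivalently, it is a form of degree $d$ in $x\in\xi^\perp$. The field $Z$ raises the order by one. The coefficients that occur below lie in $W^{-1,\infty}$. This space is a module over the Lipschitz functions, and Leibniz's rule holds for the product of a bounded function and a Lipschitz function.

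\begin{lem}\label{key}
Let $q=1$, or let $q$ be the product of the coordinates of $x$ in a Lipschitz orthonormal frame of $\xi^\perp$. Let $v$ be odd and Lipschitz, and suppose that
\begin{equation}\label{rel}
qv_\xi+lv_t=B,\qquad Zq+l=\Lambda q
\end{equation}
almost everywhere. Here $l,\Lambda$ have order $1$ and $B$ has order $2$, all with bounded coefficients. Let $d_m(\xi)$ be the Fourier coefficients of $v_t$. After shrinking $O$, one of the following holds.

{\rm(a)} The sequence $d_3,d_5,\dots$ is not a geometric progression, and $Zl=q+\Lambda l$.

{\rm(b)} We have $d_{2j+3}=d_3z^j$ with $d_3\ne0$ and $0<|z|<1$. There is a quadratic form $Q$ on $\R^3$ such that each $Q_P$ is a positive multiple of $|1-ze^{2i\theta}|^2$.

{\rm(c)} We have $d_m=0$ for $m\ge5$, and $v$ agrees with a cubic form on $S^2$ near the planes from $O$.
\end{lem}

\begin{proof}
Apply $Z$ to the first equation in \eqref{rel}, and use both equations to remove $v_\xi$. This gives
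\[
rv_t=ZB-\Lambda B,\qquad\text{where } r=Zl-q-\Lambda l .
\]
The product is understood through the Fourier coefficients $d_m$, which are Lipschitz in $\xi$. The right-hand side has order $3$, and $r$ has order $2$. Hence
\begin{equation}\label{rec}
r_2d_{m-2}+r_0d_m+\overline{r_2}\,d_{m+2}=0,\qquad m=5,7,\dots,
\end{equation}
with $r_0$ real.

Suppose that a square-summable sequence satisfies a nontrivial recurrence of this form with constant coefficients. If $r_2=0$, it vanishes for $m\ge5$. Otherwise the product of the two characteristic roots has modulus one, so at most one root lies in the open unit disc. In both cases $d_{2j+3}=d_3z^j$ with $|z|<1$.

{\bf Case 1.} The sequence is not of this form at some $\xi_0$. Then finitely many of the equations \eqref{rec} form a real linear system of rank three for $(r_0,r_2)$. Its matrix has a Lipschitz left inverse near $\xi_0$. So $r=0$ there, which is (a).

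{\bf Case 2.} The sequence is geometric throughout $O$, and $d_5\ne0$ somewhere. We may assume that $d_5\neq0$ everywhere. In the complex coordinate $X=|x|e^{i\theta}$ on $P$,
\[
|x|\,v_t=2\operatorname{Re}\Big(d_1X+\frac{d_3X^2}{\overline X-zX}\Big).
\]
Put $J=x\times\nabla v=|x|(v_t\xi-v_\xi t)$. By \eqref{rel}, $J$ is rational of bounded degree on almost every $P$. Being bounded on the circle, it has no real poles. So its poles on the complexification of $P$, apart from zeros of $|x|^2$, are exactly the two simple zeros of $|\overline X-zX|^2$.

By Lemma \ref{kron}, $J$ is a rational function on $\R^3$. Write its least denominator as $|x|^{2j}Q$, with $Q$ prime to $|x|^2$. Restriction to a generic plane causes no cancellation. Hence $Q$ is quadratic, and $Q_P$ is proportional to $|\overline X-zX|^2$. This is (b).

{\bf Case 3.} We have $d_m=0$ on $O$ for all $m\ge5$. Then $|x|^2v$ is a cubic form on each plane, and Lemma \ref{kron} gives (c).
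\end{proof}

Cubic forms are the source of the threefold symmetries found in \cite{MRS}. They cause no trouble here.

\begin{lem}\label{cubic}
Let $f,g$ be congruent on all planes from $O\subset\HH$. Then $o$ and $o'$ cannot both agree with cubic forms on $S^2$ near these planes.
\end{lem}

\begin{proof}
Let $T,T'$ be such forms. On a plane with orthonormal basis $a,b$, the third Fourier coefficient of $T$ is $T(a-ib)/8$. It is nonzero, since $o$ is not linear there, and congruence gives $|T'(a-ib)|=|T(a-ib)|$. The points $a-ib$ fill an open subset of the complex projective conic $\sum x_i^2=0$. So $T'/T$ is a constant of modulus one on this conic. Complex conjugation shows that the constant is real. Thus $o'\equiv\pm o$ on these planes, contrary to $O\subset\HH$.
\end{proof}

\begin{prop}\label{norot}
There is no nonempty open set $O\subset\HH$ on each plane of which $f,g$ are congruent by a rotation.
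\end{prop}

\begin{proof}
Suppose that there is. By Lemma \ref{select} we may assume that
\[
o'(x)=o(x')+\la p(\xi),x\ra,\qquad x'=x\cos\alpha+t\sin\alpha,
\]
with $\alpha$ and $p$ Lipschitz. Since $O\subset\HH$, we have $\sin\alpha\ne0$. With $t'=\xi\times x'$,
\[
Zx'=(Z\alpha)t'+\xi\sin\alpha,\qquad Z\alpha=-\alpha_{x'}\sin\alpha-\alpha_{t'}\cos\alpha .
\]
Apply $Z$ to the identity and rename $x'$ as $x$. We obtain \eqref{rel} for $o$, with
\[
q=1,\qquad l=\Lambda=-\alpha_x-\alpha_t\cot\alpha .
\]
Replacing $\alpha$ by $-\alpha$ gives \eqref{rel} for $o'$, with $l'=\alpha_x-\alpha_t\cot\alpha$. The Fourier coefficients satisfy $d_m'=e^{im\alpha}d_m$ for $m\ge3$. So the same alternative of Lemma \ref{key} holds for both functions. Lemma \ref{cubic} excludes (c).

{\bf Case (a).} Here $Zl=1+l^2$ and $Zl'=1+l'^2$. Put $\beta=\cot\alpha$. Then $l=\sigma+\sigma'$ and $l'=\sigma-\sigma'$, where
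\[
\sigma=\frac{\beta\beta_t}{1+\beta^2},\qquad \sigma'=\frac{\beta_x}{1+\beta^2}.
\]
The two equations become $Z\sigma'=2\sigma\sigma'$ and $Z\sigma=1+\sigma^2+\sigma'^2$.

Since $Z\beta_x=-\nabla^2\beta(x,t)$, the first reduces to $\nabla^2\beta(x,t)=0$. So the spherical Hessian of $\beta$ is a distribution $\gamma$ times the metric. Taking the divergence gives $\nabla\gamma=-\nabla\beta$. Hence $\beta=\beta_0+\la p_0,\xi\ra$ with constant $\beta_0$ and $p_0$.

Now $Z\beta_t=\beta-\beta_0$ and $\beta_x^2+\beta_t^2=|p_0|^2-(\beta-\beta_0)^2$. The second equation reads
\[
\beta(\beta-\beta_0)(1+\beta^2)=(1+\beta^2)^2+|p_0|^2-(\beta-\beta_0)^2 .
\]
This is impossible if $p_0=0$. If $p_0\ne0$, it is a polynomial identity in $\beta$. The cubic term gives $\beta_0=0$, and the constant term then gives $1+|p_0|^2=0$, which is also impossible.

{\bf Case (b).} Let $Q,Q'$ be the forms for $o,o'$. Since $z'=e^{2i\alpha}z$, the eigenvalues of $Q_P$ and of $Q'_P$ have the same ratio. The trace and the determinant of $Q_P$ are the quadratic forms
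\[
\tau(\xi)=(\operatorname{tr}Q)|\xi|^2-Q(\xi),\qquad \delta(\xi)=\la(\operatorname{adj}Q)\xi,\xi\ra .
\]
Therefore $\tau^2\delta'=\tau'^2\delta$ as polynomials.

If $Q$ is nonsingular, then $\delta$ is irreducible. It occurs to an odd power on the right, so it divides $\delta'$. The case of nonsingular $Q'$ is symmetric. If both forms are singular, they are positive semidefinite of rank two. Then $\delta,\delta'$ are squares of linear forms, while $\tau,\tau'$ are positive definite and hence irreducible. So $\tau$ divides $\tau'$.

In every case $Q'$ is proportional to $Q$. Thus $z'=z$ and $\sin\alpha=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
Let $f=h_K$ and $g=h_L$. If the conclusion fails, neither $u$ nor $w$ is linear. By Lemma \ref{mix} there is $P\in\HH$. This contradicts Proposition \ref{norot} in a three-dimensional subspace containing $P$.
\end{proof}

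\section{Proof of Theorem \ref{tC} for $k=2$}\label{s5}

Assume that $f,g$ are congruent on every plane, and that neither $u$ nor $w$ is linear. Until Proposition \ref{three} we keep $n=3$.

Let $a(\xi)$ and $b=\xi\times a$ be a Lipschitz orthonormal frame. Write $x=ca+sb$ and $\varphi x=ca-sb$. We call an odd function $v$ \emph{symmetric about $a$} if $v\circ\varphi\equiv v$ on $P$, that is, if
\begin{equation}\label{sym}
v(x)-v(\varphi x)=2v(b)s .
\end{equation}
If $g\equiv f\circ\varphi$ on $P$, then $u$ is symmetric about $a$ and $w$ is symmetric about $b$.

Consider the $1$-form $\omega=\la da,b\ra$, with components $\omega_a,\omega_b$. Put $\hat\omega=\omega(-t)=s\omega_a-c\omega_b$. Then
\[
Zc=\hat\omega s,\qquad Zs=-\hat\omega c,\qquad Z(\varphi x)=2\hat\omega\,\xi\times\varphi x-2cs\,\xi .
\]
Apply $Z$ to \eqref{sym} and then replace $s$ by $-s$. We obtain \eqref{rel} with
\begin{equation}\label{coef}
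q=cs,\qquad l=-s\omega_a-c\omega_b,\qquad \Lambda=-2(c\omega_a+s\omega_b)=-2\omega(x).
\end{equation}
The second equation in \eqref{rel} follows from $Zq=\hat\omega(s^2-c^2)$. Replacing $(a,b)$ by $(b,-a)$ changes the signs of both $q$ and $l$. So functions symmetric about $b$ also satisfy \eqref{rel} with the coefficients \eqref{coef}.

Call $P\in\HH$ \emph{regular with form $Q$} if on all nearby planes $Q$ is not scalar, and $f,g$ are congruent by the reflection in a principal axis of $Q$.

\begin{prop}\label{local}
The regular planes are dense in $\HH$.
\end{prop}

\begin{proof}
By Lemma \ref{select} and Proposition \ref{norot}, every nonempty open subset of $\HH$ contains a disc $O$ on which the congruences are reflections $\varphi$ as above. Apply Lemma \ref{key} to $u$ and $w$. By Lemma \ref{cubic}, alternative (c) does not hold for both. Suppose that (b) holds for one of them. By symmetry, $z$ is real when $\theta$ is measured from $a$. So $a,b$ are the principal axes of $Q_P$, and we are done.

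Suppose that (a) holds, so that $r=Zl-q-\Lambda l=0$. From \eqref{coef}, the values of $r$ at $x=a$ and at $x=b$ are
\[
\partial_b\omega_b-3\omega_a\omega_b\qquad\text{and}\qquad-\partial_a\omega_a-3\omega_a\omega_b .
\]
Since $\operatorname{div}a=\omega_b$ and $\operatorname{div}b=-\omega_a$, it follows that $\operatorname{div}\omega=\partial_a\omega_a+\partial_b\omega_b=0$. So there is a Lipschitz function $\psi$ on $O$ with $\psi_t=\omega(x)$. In other words, $\Lambda=2Z\psi$.

The vector $Y=q\xi+lt$ satisfies
\[
ZY=(Zq+l)\xi+(Zl-q)t=\Lambda Y .
\]
Hence $e^{-2\psi}Y$ is annihilated by $Z$, so it depends only on $x$. It is quadratic on each plane and orthogonal to $x$. By Lemma \ref{kron}, after shrinking $O$ it is a quadratic vector field orthogonal to $x$. Such a field has the form $x\times Mx$ for a matrix $M$.

Taking the $\xi$-component gives $\la Mx,t\ra=e^{-2\psi}cs$. In particular $\la Ma,b\ra=\la Mb,a\ra=0$ for all $\xi\in O$. So $M$ is symmetric, it is not scalar on $P$, and $a,b$ are its principal axes there.
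\end{proof}

For a nonscalar form $Q$ let $D$ be the vector field $x\times Qx$. Its integral curves lie in the level sets of $Q$. If $Q$ has a double eigenvalue we call it \emph{axial}. It is then equivalent to $x_3^2$ in suitable coordinates, and $D$ is a multiple of $x_3R$, where $R$ generates the rotations about $e_3$.

We say that $v$ is \emph{adapted to $Q$} on an open set if the following holds almost everywhere on it. For nonaxial $Q$, we require $D(v-\ell)=0$ for a linear function $\ell$. For axial $Q$, we require that $Rv$ be a linear function. In both cases $Dv$ is a quadratic form.

\begin{lem}\label{adapt}
Let $v$ be odd and Lipschitz. Suppose that on every plane from an open set $O$ the form $Q$ is not scalar, and $v$ is symmetric about one of its principal axes. Then $v$ is adapted to $Q$ near each $P\in O$.
\end{lem}

\begin{proof}
Locally the axes $a,b$ are smooth, and $O$ is the union of two relatively closed sets, one for each axis. A Lipschitz function has zero gradient almost everywhere on its zero set. So \eqref{sym} can be differentiated as above, and $\la\nabla v,Y\ra$ is a quadratic form on almost every plane, where $Y=q\xi+lt$.

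The same computation for the identity $Q\circ\varphi=Q$ gives $\la\nabla Q,Y\ra=0$. Also $\la D,\xi\ra=(Q(b)-Q(a))cs$. Hence $D=(Q(b)-Q(a))Y$ on the plane. By Lemma \ref{kron}, $Dv$ equals a quadratic form $B$ near $P$. If $Q$ is axial, then $|B|\le C|x_3|$ there. So $x_3$ divides $B$, and we are done.

Let $Q$ be nonaxial and diagonal. Then $D=(c_1x_2x_3,c_2x_3x_1,c_3x_1x_2)$ with all $c_i\ne0$. Subtracting a linear function from $v$, we may assume that $B=\sum\beta_ix_i^2$. After moving $P$ slightly, we may also assume that $P$ contains no eigenvector of $Q$, and that $v$ is symmetric about $a$ on all nearby planes.

Let $x,y$ lie on an integral curve of $D$ near $a$. The principal axes of $\spn(x,y)$ are $x\pm y$, so \eqref{sym} reads $v(y)-v(x)=v(y-x)$. Letting $y\to x$ gives $B(x)=v(D(x))$.

We may take $x=D(z)$ for any $z$ near $b$. Since
\[
D(D(z))=-\det(z,Qz,Q^2z)\,z=c_0z_1z_2z_3\,z,\qquad c_0\ne0,
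\]
we find that on an open set near $b$
\[
c_0v(z)=\beta_1c_1^2\frac{z_2z_3}{z_1}+\beta_2c_2^2\frac{z_3z_1}{z_2}+\beta_3c_3^2\frac{z_1z_2}{z_3}.
\]
If $\beta_i\ne0$, then $Dv$ has a pole along $z_i=0$. As $Dv=B$, all $\beta_i$ vanish.
\end{proof}

A function on an open subset of $S^2$ is \emph{affine} if it is a linear function plus a constant.

\begin{lem}\label{two}
Let $Q_1,Q_2,|x|^2$ be linearly independent, and let $D_1,D_2$ be the corresponding fields. Let $v$ be Lipschitz on a connected open set $\Omega\subset S^2$.

{\rm(i)} If $Q_1$ is nonaxial, $D_1v=0$, and $D_2v$ is a quadratic form $B$, then $v$ is constant.

{\rm(ii)} If $v$ is adapted to both forms, then $v$ is affine.
\end{lem}

\begin{proof}
(i) Let $Q_1$ be diagonal with decreasing eigenvalues. The integral curves of $D_1$ around $e_1$ are symmetric under $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. Those around $e_3$ are symmetric under $x_1\mapsto-x_1$. So a rational function annihilated by $D_1$ is even in each variable.

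The cubic form $\Delta=D_2Q_1=-D_1Q_2$ is not zero. Otherwise $Q_2$ would be diagonal, and then $\Delta$ would be a nonzero multiple of $x_1x_2x_3$, by independence. The spherical gradients satisfy $\nabla v=(B/\Delta)\nabla Q_1$. Taking the curl gives $D_1(B/\Delta)=0$. Since $B/\Delta$ is odd, it vanishes.

(ii) By (i) we may assume that both forms are axial. Their axes are different. The functions $R_1v$ and $R_2v$ are linear, and hence so is $[R_1,R_2]v$. Thus $x\times\nabla v=Mx$ for a matrix $M$. Since $\la Mx,x\ra=0$, we have $Mx=x\times p$ for some $p$. So $v-\la p,x\ra$ is constant.
\end{proof}

\begin{prop}\label{three}
For $n=3$, after subtracting linear functions from $u$ and $w$, the functions $f,g$ form a $Q$-pair satisfying {\rm(E$_2$)}.
\end{prop}

\begin{proof}
{\bf Step 1.} \emph{All regular planes have equivalent forms.} Let $S_u$ be the set of points of $S^2$ near which $u$ is not affine, and define $S_w$ likewise. Let $P$ be regular with form $Q$. By Lemma \ref{adapt}, $u$ and $w$ are adapted to $Q$ near $P$. So $S_u$ and $S_w$ are invariant there under the local flow of $D$.

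We claim that near $P$ the set $S_u$ contains an arc of an integral curve that does not lie in a great circle. Suppose not. If $Q$ is nonaxial, then $u-\ell$ is locally constant off finitely many circles and points. It is therefore constant near $P$, which contradicts $P\in\HH$. If $Q$ is axial, take a nearby plane in $\HH$ that misses the poles. On it, $u$ is affine on each of the two half-circles cut off by the equator. Being odd and continuous, it is linear there, again a contradiction. The same claim holds for $S_w$.

Now let $P_1,P_2$ be regular with forms $Q_1,Q_2$. Take such arcs $\gamma_1\subset S_u$ near $P_1$ and $\gamma_2\subset S_w$ near $P_2$. Some plane crosses both arcs transversally, so an open set of planes meets both. By Lemma \ref{kron}, neither $u$ nor $w$ is linear on all planes of a nonempty open subset of this set. Hence it meets $\HH$, and so it contains a regular plane, with form $Q$ say. Apply Lemma \ref{two}(ii) at the two crossing points. It shows that $Q$ is equivalent to $Q_1$ and to $Q_2$.

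{\bf Step 2.} \emph{Both functions are adapted on the whole sphere.} Let $Q$ be the common form. By density and compactness, a reflection in a principal axis is a congruence on every $P\in\HH$ on which $Q$ is not scalar.

Consider the open set of planes on which $w$ is not linear and $Q$ is not scalar. On each of them $u$ is symmetric about a principal axis, since either the plane is in $\HH$ or $u$ is linear on it. So Lemma \ref{adapt} applies. Any two planes meet, so the quadratic form $Du$ is the same near all of them. By Lemma \ref{mix} these planes cover the sphere except for at most two points. Thus $u$ is adapted to $Q$ on $S^2$.

In the axial case the linear function $Ru$ has mean zero on each parallel, so it equals $R\ell$ for a linear $\ell$. The same applies to $w$. After subtracting linear functions, $u$ and $w$ are constant along all integral curves of $D$.

{\bf Step 3.} \emph{The supports.} Suppose that $Q$ is axial. Then $u$ and $w$ are odd functions of $x_3$, and a plane through $e_3$ belongs to $\HH$. On this plane one of them is symmetric about the axis $x_3=0$. That function is then linear, a contradiction.

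So $Q$ has eigenvalues $\lambda_1>\lambda_2>\lambda_3$. The level set $Q=\lambda_2$ is connected and centrally symmetric, so $u=w=0$ on it. Hence $u=u_1+u_3$, where $u_i$ is $\sgn x_i$ times a function of $Q$, with $u_1$ supported in $\{Q\ge\lambda_2\}$ and $u_3$ in $\{Q\le\lambda_2\}$. Likewise $w=w_1+w_3$.

The plane $\spn(e_1,e_3)$ meets every level set, so $u$ and $w$ are nonzero on it. They vanish at four points of its great circle, so it belongs to $\HH$. Replacing $Q$ by $-Q$ if necessary, we may assume that the congruence $\varphi$ on this plane fixes $e_1$. Then $u-u\circ\varphi=2u_3$ and $w+w\circ\varphi=2w_1$ are linear on it. Each vanishes on an arc, so $u_3=w_1=0$. Thus $f,g$ form a $Q$-pair.

Finally, a plane on which neither $u$ nor $w$ vanishes identically lies in $\HH$, and $Q$ is not scalar on it. So (E$_2$) follows from Step 2.
\end{proof}

\begin{prop}\label{all}
Proposition \ref{three} holds for every $n\ge3$.
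\end{prop}

\begin{proof}
In every three-dimensional subspace $V$ containing a plane from $\HH$, Proposition \ref{three} gives linear functions $\ell_V,\ell'_V$ and a form $Q^V$. We glue these together.

{\bf Step 1.} \emph{The linear functions.} Let $P\in\HH$ and $P\subset V$. On $P$ we have $u=\ell_V$ on the closed arcs where $Q^V\le\lambda_2(Q^V)$. The function $w-\ell'_V$ is nonzero, is supported in these arcs, and vanishes at their ends. The arcs are shorter than $\pi$. So they contain an interior point $y$ near which $w|_P$ is not linear.

For another $V'\supset P$, the point $y$ must lie in the corresponding closed arcs. Thus $\ell_{V'}=u=\ell_V$ on one side of $y$. So $\ell_V|_P$ depends only on $P$.

Two planes that meet in a line span a three-dimensional subspace, so these restrictions define one function on the union of $\HH$. By Lemma \ref{kron} it equals a linear function $\ell$ near a fixed $P_0\in\HH$. Then $\ell_V=\ell|_V$ for all $V\supset P_0$. Subtract $\ell$ from $u$, and treat $w$ in the same way. Now $uw=0$ on $\R^n$.

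Call a subspace \emph{admissible} if neither $u$ nor $w$ vanishes identically on it. Since $uw=0$, the admissible planes are exactly those of $\HH$. By Lemma \ref{pair}(iii), $\ell_V=\ell'_V=0$ for every admissible three-dimensional $V$.

{\bf Step 2.} \emph{The form.} Let $P\in\HH$ and $P\subset V$. On the projective line of $P$, consider the smallest arc that contains $\{u\ne0\}$ and misses $\{w\ne0\}$. Its midpoint is the major principal axis $a$ of $Q^V$ on $P$. So the axes $a,b$ do not depend on $V$.

Fix $0<t_1<t_2<\max_{P_0}|u|$, the maximum being taken over unit vectors. Let $\HH'$ be the open set of $P\in\HH$ with $\max_P|u|>t_2$. If $V$ contains such a plane, normalize $Q^V$ so that its least value on $\{|u|=t_i\}$ is $i$, for $i=1,2$. On $P\in\HH'$, the form $Q^V$ then takes the value $i$ at the first point on the way from $b$ to $a$ where $|u|=t_i$. So its restriction to $P$ depends only on $P$.

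By Lemma \ref{kron} these restrictions define a quadratic form near each $P\in\HH'$. Intersecting planes give the same form. Any two planes of $\HH'$ meet a third: it is spanned by a unit vector of the first with $|u|>t_2$ and a vector of the second with $w\ne0$. We thus obtain a single form $Q$.

Changing $t_1,t_2$ replaces $Q$ by some $\alpha Q+\beta|x|^2$ with $\alpha>0$, as one sees in the subspaces $V\supset P_0$. Since $t_2$ can be arbitrarily small, we may take $Q^V=Q_V$ for every admissible $V$.

{\bf Step 3.} \emph{The supports.} Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $Q$, with eigenvectors $e_i$. Fix a unit vector $y$ with $w(y)\ne0$. Suppose that $u(x)\ne0$ and $\lambda:=Q(x)\le\lambda_2$ for a unit vector $x$.

There is a plane through $x$ on which $Q\ge\lambda$. Take $\spn(e_1,e_2)$ if it contains $x$. Otherwise take $\spn(x,z)$, where $0\neq z\in\spn(e_1,e_2)$ is orthogonal to $Qx-\lambda x$. In an admissible $V$ containing this plane and $y$, the middle eigenvalue is at least $\lambda$. So $u(x)=0$, a contradiction. Hence $u$ vanishes outside $\{Q>\lambda_2\}$, and $\lambda_1>\lambda_2$.

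Let $P_1=\spn(e_1,y)$. Inside an admissible $V\supset P_1$, the function $u$ is $\sgn x_1$ times a function of $Q$. That function vanishes below $Q(y)$, and so it is determined by $u|_{P_1}$. In particular $P_1$ is admissible, and so is every $V\supset P_1$. These subspaces cover $\R^n$, so $u=\sgn(x_1)F_+(Q)$. The same argument applies to $w$. Condition (E$_2$) is inherited from the subspaces $V$.
\end{proof}

Taking $f=h_K$ and $g=h_L$, we obtain Theorem \ref{tC} for $k=2$.

\section{Proof of Theorem \ref{tC} for $k\ge3$ and of Theorem \ref{tD}}\label{s6}

\begin{prop}\label{even}
Let $3\le k\le n-1$. If a $Q$-pair of Lipschitz functions is congruent on all $H\in G(n,k)$, then $e$ is a function of $Q$.
\end{prop}

\begin{proof}
Restricting to subspaces that contain $e_1$ and $e_n$, we may assume that $n=k+1$. We use the notation of Lemma \ref{pair}(i). Call an admissible hyperplane $H=\xi^\perp$ \emph{generic} if $\xi_1\xi_n\ne0$ and the spectrum of $Q_H$ is not symmetric about its mean.

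Symmetry of the spectrum is an algebraic condition on $\xi$. It does not always hold, because for $\xi\in\spn(e_1,e_2)$ only the eigenvalue $\mu_1$ varies. So the generic hyperplanes are open and dense among the admissible ones.

{\bf Step 1.} \emph{The congruences.} Let $g=f\circ\varphi+\ell$ on a generic $H$. Then $e\circ\varphi=e$ and $o'=o\circ\varphi+\ell$ on $H$.

Suppose that $Q$, $Q\circ\varphi$ and $|x|^2$ are linearly independent on $H$. They remain so on some admissible three-dimensional $V\subset H$, where $Q$ is nonaxial. By Lemma \ref{two}(i), $o'$ is constant on $S^{n-1}\cap V$, which is false.

So $Q\circ\varphi$ is equivalent to $Q_H$, and it has the same spectrum. By genericity it equals $Q_H$. Lemma \ref{pair}(i) then gives $o\circ\varphi=\pm u\pm w$. Hence $\ell$ vanishes on the level set $Q=\lambda_2$, which spans $H$. Therefore $\ell=0$ and
\begin{equation}\label{comm}
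\varphi Q_H=Q_H\varphi,\qquad\varphi\eta_1=\eta_1,\qquad\varphi\eta_k=-\eta_k .
\end{equation}

{\bf Step 2.} \emph{Differentiation.} By Lemma \ref{select}, every nonempty open set of generic hyperplanes contains a nonempty open set $O$ on which $\varphi$ is Lipschitz in $\xi$. Extend $\varphi$ to $\R^n$ by $\varphi\xi=\xi$. Fix a point $\xi\in O$ at which $\varphi$ is differentiable. For $x\in H$ consider the linear map
\[
A_x\zeta=(\partial_\zeta\varphi)x,\qquad\zeta\in H\cap x^\perp .
\]
Moving $\xi$ within $x^\perp$ does not change $|\varphi x|$, $Q(\varphi x)$ or $e(\varphi x)$. So the image of $A_x$ is tangent at $\varphi x$ to the level set of $Q$. It is also orthogonal to $\nabla e(\varphi x)$ whenever this gradient exists.

We claim that $A_x$ is injective for almost all $x$. Failure of injectivity is an algebraic condition, so it suffices to consider $x=\eta_1+\eta_k$. Let $A_x\zeta=0$. Differentiating $\la\varphi x,\xi\ra=\la x,\xi\ra$ gives $\la\varphi x,\zeta\ra=0$. So $\zeta$ lies in $M=H\cap\{\eta_1,\eta_k\}^\perp$.

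For $j=1,k$ we have $Q\eta_j=\mu_j\eta_j+c_j\xi$, where $c_j\ne0$ because $\xi_1\xi_n\ne0$. Differentiation gives $\partial_\zeta\eta_j=c_j(Q_M-\mu_j)^{-1}\zeta$. By \eqref{comm},
\[
A_x\zeta=\big[c_1(I-\varphi)(Q_M-\mu_1)^{-1}-c_k(I+\varphi)(Q_M-\mu_k)^{-1}\big]\zeta .
\]
The operators $\varphi$ and $Q_M$ commute on $M$. So the eigenvalues of the bracket have the form $(1-\nu)r+(1+\nu)r'$, with $|\nu|=1$ and with $r,r'$ real and nonzero. Such a number is not zero, since $|r+r'|\ne|r-r'|$. This proves the claim.

Thus for almost all $(\xi,x)$ the image of $A_x$ has dimension $n-2$, and is the whole tangent space of the level set. So the spherical gradients of $e$ and $Q$ are parallel almost everywhere on the union of the hyperplanes from $O$. Hence, for $H\in O$, the function $e$ is constant on each component of a regular level set of $Q_H$. As $k\ge3$, such a level set is connected or consists of two antipodal components.

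Since $e$ is even and continuous, $e(x)=e(x^*)$ for all unit vectors $x\in H$. Here $x^*$ is a unit vector in $\spn(\eta_1,\eta_k)$ with $Q(x^*)=Q(x)$. By density this holds for every admissible $H$. Taking $H$ to contain $e_1$, $e_n$ and $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tC} for $3\le k\le n-2$]
Apply Lemma \ref{radon}, Proposition \ref{all} and Proposition \ref{even} to $h_K$ and $h_L$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tD}]
The functions $f=\rho_K$ and $g=\rho_L$ are strictly congruent on all $H\in G(n,k)$, and so are $f^2$ and $g^2$. By Funk's theorem $o^2=o'^2$, that is, $uw=0$. Both factors are nonzero, because $L\ne\pm K$. So neither is linear. Now argue as for Theorem \ref{tC}. By Lemma \ref{pair}(iii), no linear functions have to be subtracted.
\end{proof}

For hyperplanes Lemma \ref{radon} is not available. It can be replaced by a topological argument under a hypothesis that the bodies in \cite{Z} satisfy.

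\begin{prop}\label{hyper}
Let $n\ge4$, and let $f,g$ be Lipschitz functions that are strictly congruent on every hyperplane, with $g\ne f$ and $g\ne f(-\,\cdot)$. Suppose that, on the set of hyperplanes where neither $u$ nor $w$ vanishes identically, the congruences can be chosen to be involutions $\varphi_H$ depending continuously on $H$. Then $f,g$ form a $Q$-pair, and $e$ is a function of $Q$.
\end{prop}

\begin{proof}
As before $uw=0$. It is enough to show that $f,g$ are congruent on every plane $P$; we then conclude as in the last proof. We may assume that $P=\spn(x,y)$ with $u(x)\ne0$ and $w(y)\ne0$.

The hyperplanes $H\supset P$ form a projective space of dimension $m=n-3$. On each of them $u\circ\varphi_H=u$ and $w\circ\varphi_H=-w$. Decompose $x=x_++x_-$ and $y=y_++y_-$ along the $\pm1$ eigenspaces of $\varphi_H$. Since $u$ and $w$ are odd, $x_+\ne0$ and $y_-\ne0$.

The bundle with fibre $H/\spn(x_+,y_-)$ has rank $m$. Its total Stiefel--Whitney class is the inverse of that of the tautological line bundle, so its top class is nonzero. Hence its section $y_++x_-$ vanishes at some $H$. For this $H$ we have $P=\spn(x_+,y_-)$, so $P$ is invariant under $\varphi_H$.
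\end{proof}

\begin{rem}
We do not know whether Theorems \ref{tC} and \ref{tD} hold for $k=n-1\ge3$ without such a hypothesis. By Propositions \ref{all} and \ref{even}, this is the same as asking whether Lemma \ref{radon} remains true for hyperplanes.
\end{rem}

\end{document}
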